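\documentclass[12pt]{amsart}

\usepackage{stmaryrd}
\usepackage{amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\spl}{\mathfrak{s}}
\newcommand{\covM}{\mathrm{cov}(\mathcal{M})}
\newcommand{\addM}{\mathrm{add}(\mathcal{M})}
\newcommand{\nonM}{\mathrm{non}(\mathcal{M})}
\newcommand{\nonN}{\mathrm{non}(\mathcal{N})}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\bv}[1]{\llbracket #1\rrbracket}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\title{Additivity of Ramsey null sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

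\begin{abstract}
  We prove the consistency of $\aleph_1<\covM<\hh$, where $\hh$ is the
  additivity of the ideal of Ramsey null sets. More precisely, we
  realize all values of $\pp$, $\covM$, $\hh$ and $\cc$ with
  $\covM<\hh$ which are permitted by the classical ZFC restrictions.
  For instance, $\aleph_1<\pp<\covM<\hh<\cc$ is consistent. The proof
  uses a ccc iteration of arbitrary length whose limit stages are
  spaces of bounded martingales. It diagonalizes all filters generated
  by fewer than a prescribed number of sets, while the covering number
  of the meager ideal stays at that number.
\end{abstract}

\maketitle

\section{Introduction}

The space $[\omega]^\omega$ carries two topologies which satisfy the
Baire category theorem. One is the usual Polish topology. The other is
the Ellentuck topology \cite{ellentuck}, whose meager sets are the
\textit{Ramsey null} sets. The least number of meager sets needed to
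cover the space is $\covM$ for the first topology. For the second,
Plewik \cite{plewik} showed that both the covering number and the
additivity are equal to the \textit{distributivity number} $\hh$ of
Balcar, Pelant and Simon \cite{bps}. This is the least size of a
family of dense open subsets of $([\omega]^\omega,\subseteq^*)$ with
empty intersection. Both $\covM$ and $\hh$ are at least the
pseudointersection number $\pp$.

The forcing associated with the Ramsey null sets is the Mathias
forcing. Sabok \cite{sabok} proved that the codes for Ramsey positive
analytic sets form a $\mathbf{\Sigma}^1_2$-complete set, and hence
that the Mathias forcing falls outside Zapletal's theory of countable
support iterations of idealized forcing \cite{zapletal}. Here we are
concerned with a more basic difficulty in iterating it. A countable
support iteration of the Mathias forcing gives
$\covM=\aleph_1<\hh=\aleph_2$ (see \cite{blass}, and
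\cite{shelah:spinas} for a strengthening), but such iterations never
give $\cc>\aleph_2$. Finite support iterations add Cohen reals at
limit stages and therefore force $\hh\leq\nonM\leq\covM$. Adding many
random reals at the end makes $\hh=\aleph_1$. Brendle's shattered
iterations \cite{brendle:shattered} give $\aleph_1<\covM<\nonM$, but
in his model $\hh\leq\nonN=\covM$. We know of no earlier model of
$$\aleph_1<\covM<\hh.$$
Such a model must contain Cohen reals over all submodels of size
$\aleph_1$, so it cannot have the Laver property over a model of CH.
We prove the following.

\begin{theorem}\label{main}
  Assume GCH. Let $\theta\leq\lambda<\kappa$ be uncountable regular
  cardinals and let $\chi$ be a cardinal with $\cf\chi\geq\kappa$.
  There is a cofinality preserving generic extension in which
  $$\pp=\theta,\quad \addM=\covM=\lambda,\quad
  \hh=\dd=\kappa,\quad \cc=\chi.$$
\end{theorem}

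None of the assumptions on the four cardinals can be dropped. Indeed,
$\pp$ and $\hh$ are regular and uncountable, $\pp\leq\covM$ and
$\hh\leq\cf\cc$. Moreover, if $\covM<\hh$, then
$\covM=\min(\bb,\covM)=\addM$ is regular. In the model we also have
$\bb=\spl=\kappa$. For these and the other ZFC facts about cardinal
invariants we refer to \cite{blass}.

The proof is based on a limit construction for Boolean algebras with
strictly positive finitely additive measures. The successor steps of
our iteration are atomic. Each of them picks an integer according to a
finitely additive measure on $\omega$. New reals appear at limit
stages, where we take the algebra of bounded martingales. The chain
condition is then automatic, and preservation at limit stages reduces
to a supermartingale inequality. The main work is to show that
suitable measures on $\omega$ exist at every stage.

Several ingredients have a history. Finitely additive measures were
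used in finite support iterations by Kamburelis \cite{kamburelis} and
Shelah \cite{shelah:null}, see also \cite{cmu}, and limits modelled on
measure algebras appear in \cite{brendle:shattered}. The lattice
structure on martingales is the classical one on bounded harmonic
functions. Lemmas \ref{cantelli} and \ref{levy} are analogues of
results of Purves and Sudderth \cite{purves} on the strategic measures
of Dubins and Savage \cite{dubins}. Building a measure from successive
convex combinations goes back to Mokobodzki \cite{meyer}. Extending a
measure to a random extension by Radon--Nikodym derivatives is an idea
of Solovay, which is used in \cite{pmeasure} to construct P-measures.
Lemma \ref{bounding} is related to Brendle's theorem
\cite{brendle:classical} that a Laver or Mathias real forces
$\dd=\aleph_1$.

\section{Notation}

For a complete Boolean algebra $B$ we write $C(B)$ for the space of
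continuous real functions on its Stone space. This is a Dedekind
complete vector lattice with an order unit, and every such lattice has
this form \cite[\S\S353, 363]{fremlin}. We identify $C(B)$ with the
set of $B$-names for reals which are bounded by a constant from the
ground model, modulo forced equality. The algebraic operations, the
order and the suprema of bounded sequences can then be computed in the
generic extension. Elements of $B$, in particular Boolean values
$\bv{\varphi}$, are identified with their characteristic functions.
We write $\ell^\infty(C(B))$ for the space of uniformly bounded
sequences in $C(B)$. It equals $C(B^\omega)$, and it contains $C(B)$
as the constant sequences.

Let $B$ be a complete subalgebra of $B'$. An \textit{expectation} is a
positive linear map $E:C(B')\to C(B)$ which is the identity on $C(B)$.
It is \textit{faithful} if $f\geq0$ and $Ef=0$ imply $f=0$. Every
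expectation satisfies
$$E(gf)=g\,Ef\quad\mbox{for }g\in C(B).$$
For $g=b\in B$ and $0\leq f\leq1$ this follows from
$0\leq E(bf)\leq b$ and $0\leq E((1-b)f)\leq1-b$. The general case
follows by linearity and uniform approximation.

A \textit{charge} is a finitely additive probability measure defined
on all subsets of $\omega$. We also treat it as a functional on
$\ell^\infty$, and we mark the running index by a bullet when needed.
A \textit{mean} is a charge which vanishes on finite sets. By the
displayed formula, a $B$-name for a charge is the same thing as an
expectation $\ell^\infty(C(B))\to C(B)$. It is a name for a mean
exactly when it vanishes on finitely supported sequences.

We will use the following remark without mention. Suppose that $C(B)$
has a faithful positive functional. Then $B$ is ccc in every outer
model. If the outer model has no new countable sequences of ordinals,
then $B$ is still complete there, and it has the same names for reals
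up to forced equality.

\section{Limits}

In this section we construct the limit stages of the iteration.

\begin{definition}
  A \textit{chain} is a sequence
  $\langle B_\alpha,E_\alpha:\alpha<\delta\rangle$ with the following
  properties, where $C_\alpha=C(B_\alpha)$. The algebra $B_0$ is a
  probability algebra. For $\alpha\leq\beta$, the algebra $B_\alpha$
  is a complete subalgebra of $B_\beta$, the restriction of $E_\alpha$
  to $C_\beta$ is a faithful expectation onto $C_\alpha$, and
  $E_\alpha E_\beta=E_\alpha$.
\end{definition}

We put $\E f=\int E_0f$. This functional is faithful, so all the
algebras in a chain are ccc. A \textit{martingale} is a uniformly
bounded sequence of $f_\alpha\in C_\alpha$ such that
$E_\alpha f_\beta=f_\alpha$ for $\alpha\leq\beta$. If we only require
$E_\alpha f_\beta\leq f_\alpha$, we speak of a
\textit{supermartingale}.

\begin{proposition}\label{limit}
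  Given a chain of limit length $\delta$, the space of martingales,
  ordered coordinatewise, has the form $C_\delta=C(B_\delta)$. If we
  identify $f\in C_\beta$ with
  $\langle E_\alpha f:\alpha<\delta\rangle$ and extend $E_\alpha$ by
  taking the $\alpha$-th coordinate, then we obtain a chain of length
  $\delta+1$. Moreover:
  \begin{enumerate}
  \item[(a)] If $\cf\delta>\omega$, then
    $C_\delta=\bigcup_{\alpha<\delta}C_\alpha$.
  \item[(b)] Let $\langle\alpha_n:n<\omega\rangle$ be increasing and
    cofinal in $\delta$, and let $h_n\in C_{\alpha_n}$ be uniformly
    bounded with $E_{\alpha_n}h_{n+1}\leq h_n$. If
    $\emptyset\neq\mathcal F\subseteq C_\delta$ and
    $E_{\alpha_n}f\leq h_n$ for all $f\in\mathcal F$ and all $n$, then
    $E_{\alpha_n}(\sup\mathcal F)\leq h_n$ for all $n$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Let $\mathcal F$ be a nonempty family of martingales which is
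  bounded above. Let $g$ be the coordinatewise infimum of all
  supermartingales lying above $\mathcal F$. By positivity of the
  expectations, $g$ is itself such a supermartingale. Fix
  $\beta<\delta$ and replace $g_\alpha$ with $E_\alpha g_\beta$ for
  all $\alpha<\beta$. The result is again a supermartingale above
  $\mathcal F$, so $g_\alpha=E_\alpha g_\beta$ by minimality. Thus $g$
  is a martingale, and it is the supremum of $\mathcal F$. Hence the
  martingales form a Dedekind complete vector lattice with order unit
  $1$.

  The embedding of $C_\beta$ preserves suprema. Indeed, a martingale
  lying above a set $\mathcal F\subseteq C_\beta$ lies above
  $\sup\mathcal F$ at all coordinates from $\beta$ on, and therefore
  everywhere. So $B_\beta$ is a complete subalgebra of $B_\delta$. A
  nonnegative martingale which vanishes at one coordinate vanishes at
  all of them, so the extended expectations are faithful.

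  (a) For a martingale $f$ and $\alpha\leq\beta$ we have
  $$\E\big((f_\beta-f_\alpha)^2\big)=\E(f_\beta^2)-\E(f_\alpha^2).$$
  The nondecreasing sequence of reals $\E(f_\alpha^2)$ is eventually
  constant, and hence so is $f$.

  (b) For $\alpha<\delta$ put $h'_\alpha=E_\alpha h_n$, where $n$ is
  least with $\alpha\leq\alpha_n$. Then $h'$ is a supermartingale
  above $\mathcal F$, and we have seen that $\sup\mathcal F$ is the
  least one.
\end{proof}

We call $B_\delta$ the \textit{martingale limit} of the chain. In the
next two lemmas $B_\delta$ is a martingale limit and
$\langle\alpha_n:n<\omega\rangle$ is increasing and cofinal in
$\delta$.

\begin{lemma}\label{cantelli}
  Let $f_n\in C_\delta$ be nonnegative, and suppose that
  $E_{\alpha_n}f_n\leq\varepsilon_n$ for a summable sequence of
  constants $\varepsilon_n$. Then $B_\delta$ forces
  $\sum_nf_n<\infty$.
\end{lemma}

\begin{proof}
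  Fix $k$, and for $j\geq k$ put
  $$h_j=\min\Big(1,\sum_{k\leq n<j}E_{\alpha_j}f_n
  +\sum_{n\geq j}\varepsilon_n\Big).$$
  Then $E_{\alpha_j}h_{j+1}\leq h_j$, and
  $E_{\alpha_j}\min(1,\sum_{k\leq n\leq m}f_n)\leq h_j$ for every $m$.
  By Proposition \ref{limit}(b), the function
  $g_k=\min(1,\sum_{n\geq k}f_n)$ satisfies
  $\E g_k\leq\sum_{n\geq k}\varepsilon_n$. Since $\E$ is faithful,
  $\inf_kg_k=0$.
\end{proof}

\begin{lemma}\label{levy}
  For every $f\in C_\delta$, the algebra $B_\delta$ forces
  $\lim_nE_{\alpha_n}f=f$.
\end{lemma}

\begin{proof}
  We may assume that $0\leq f\leq1$. By symmetry it suffices to show
  $\limsup_n E_{\alpha_n}f\leq f$. Otherwise there are $r\geq0$,
  $\varepsilon\in(0,1)$ and a nonzero $b\in B_\delta$ which forces
  that $f\leq r$ and that $E_{\alpha_n}f\geq r+\varepsilon$ for
  infinitely many $n$. Put $u_n=E_{\alpha_n}(1-b)$. As
  $f\leq r+(1-b)$, the condition $b$ forces $u_n\geq\varepsilon$ for
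  infinitely many $n$.

  The order of $C_\delta$ is coordinatewise and
  $1-b\not\geq\varepsilon/4$. So for some $k$ there is a nonzero
  $a\in B_{\alpha_k}$ which forces $u_k<\varepsilon/4$. For $n\geq k$
  let
  $$c_n=\bv{\exists m\in[k,n]\ u_m\geq\varepsilon},\qquad
  h_n=c_n+(1-c_n)u_n/\varepsilon.$$
  Then $c_n\leq h_n\leq1$ and
  $h_{n+1}\leq c_n+(1-c_n)u_{n+1}/\varepsilon$. It follows that
  $E_{\alpha_n}h_{n+1}\leq h_n$, and that $E_{\alpha_n}c_m\leq h_n$
  for all $m,n\geq k$. Since $b\leq\sup_mc_m$, Proposition
  \ref{limit}(b) gives $1-u_k\leq h_k$. But $a$ forces $1-u_k>3/4$ and
  $h_k<1/4$.
\end{proof}

\section{Means}

In this section we construct the means which will drive the iteration.
We fix a complete Boolean algebra $B$ and a faithful positive
functional $\E$ on $C=C(B)$ with $\E1=1$. It is given by a measure on
the Stone space of $B$, and the spaces $L^p$ refer to this measure.

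A sequence of reals is \textit{negligible} if it is $o(k^{-c})$ for
every $c$. A sequence $y\in\ell^\infty(C)$ is \textit{negligible} if
$\langle\E|y_k|:k<\omega\rangle$ is.

\begin{definition}
  A \textit{clock} is a sequence $\langle N_n:n<\omega\rangle$ of
  $B$-names for natural numbers such that $B$ forces
  $\sum_n|y_{N_n}|<\infty$ for every negligible
  $y\in\ell^\infty(C)$.
\end{definition}

Taking finitely supported $y$, we see that a clock is forced to tend
to infinity. By an \textit{averaging sequence} we mean a sequence
$v=\langle v_j:j<\omega\rangle$ of finitely supported probability
measures on $\omega$ with rational weights.

\begin{definition}
  A mean $\Xi$ is \textit{selective} if for every sequence of finite
  sets $F_j\subseteq\ell^\infty$ there is an averaging sequence $v$
  such that
  \begin{enumerate}
  \item[(S1)] $|v_j(y)-\Xi(y)|\leq2^{-j}$ for all sufficiently large
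    $j$ and all $y\in F_j$,
  \item[(S2)] $\Xi(y)\leq\limsup_jv_j(y)$ for all $y\in\ell^\infty$.
  \end{enumerate}
\end{definition}

The point of the next proposition is that the size of $B$ plays no
role.

\begin{proposition}\label{selective}
  Assume CH and let $\langle N_n:n<\omega\rangle$ be a clock. After
  adding a Cohen subset of $\omega_1$, there is a $B$-name $\Xi$ for a
  selective mean such that for every $y\in\ell^\infty(C)$
  $$\Xi(y)\leq\limsup_j\ 2^{-j}\sum_{2^j\leq n<2^{j+1}}y_{N_n}.$$
\end{proposition}

\begin{proof}
  Let $A$ be the complete subalgebra of $B$ generated by the values
  $\bv{N_n=k}$. By ccc and CH there are at most $\aleph_1$ many
  $A$-names for reals, up to forced equality. For an averaging
  sequence $v$, write $\conv_kv$ for the set of rational convex
  combinations of the $v_j$ with $j\geq k$. Let $\K$ be the set of
  $A$-names for averaging sequences. Put $v'\leq v$ if it is forced
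  that for every $k$, all but finitely many $v'_j$ belong to
  $\conv_kv$. This is a preorder of size at most $\aleph_1$. It is
  $\sigma$-closed: given a decreasing sequence
  $\langle v^i:i<\omega\rangle$, let $v_j$ name the first term of
  $v^j$ which lies in $\conv_jv^i$ for all $i\leq j$.

  \begin{lemma}\label{komlos}
    For $y\in\ell^\infty(C)$, the set of $v\in\K$ such that $B$ forces
    $\langle v_j(y):j<\omega\rangle$ to converge is dense and open.
  \end{lemma}

  \begin{proof}
    It is clearly open. For $v\in\K$ and an $A$-name $\tau$ for a
    natural number, let $K(v,\tau)$ be the closure in $L^2$ of
    $$\{s(y): s\mbox{ is an $A$-name for an element of }
    \conv_\tau v\}.$$
    For fixed $v$ these sets form a downward directed family of
    nonempty weakly compact convex sets. So their intersection $K(v)$
    is nonempty and has a unique element $h(v)$ of least norm. If
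    $v'\leq v$, then $K(v')\subseteq K(v)$ and hence
    $\|h(v')\|_2\geq\|h(v)\|_2$. As $\K$ is $\sigma$-closed, below any
    condition there is $v$ such that this norm is constant below $v$.
    By uniqueness, $h(v')$ has the same value $h$ for all $v'\leq v$.

    Choose $A$-names $s_k$ for elements of $\conv_kv$ with
    $\|s_k(y)-h\|_2\leq2^{-k}$, and put $v'_n=s_{N_n}$. Then
    $v'\leq v$, so $h\in K(v')$. Let $\tau_k$ be an $A$-name for a
    number greater than all $n$ with $N_n=k$. Choose $A$-names $s'_k$
    for elements of $\conv_{\tau_k}v'$ with
    $\|s'_k(y)-h\|_2\leq2^{-k}$. The sequence
    $e_k=|s_k(y)-s'_k(y)|$ is negligible, so $B$ forces
    $\sum_ne_{N_n}<\infty$.

    In the extension by $A$ we can write
    $$s'_{N_n}=\sum_{m>n}P(n,m)\,v'_m,$$
    where $P$ is a rational stochastic matrix with finitely supported
    rows. Put $v''_j=\sum_nP^j(0,n)\,v'_n$. Then
    $v''_j\in\conv_jv'$, so $v''\leq v'$. Moreover,
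    $v''_{j+1}=\sum_nP^j(0,n)\,s'_{N_n}$. The Markov chain given by
    $P$ visits each state at most once, so $\sum_jP^j(0,n)\leq1$.
    Therefore it is forced that
    $$\sum_j|v''_{j+1}(y)-v''_j(y)|\leq
    \sum_j\sum_nP^j(0,n)\,e_{N_n}\leq\sum_ne_{N_n}<\infty.$$
    Thus $v''$ is as required.
  \end{proof}

  \begin{lemma}\label{bounding}
    For every $B$-name $f$ for an element of $\omega^\omega$ there is
    an $A$-name which is forced to dominate $f$ eventually.
  \end{lemma}

  \begin{proof}
    Let $\tau$ range over the $A$-names for natural numbers. These
    form a directed set, and $\E\bv{f(i)\leq\tau}$ is monotone in
    $\tau$. So there are $A$-names $g_0<g_1<\dots$ such that
    $\E\bv{g_k<f(i)\leq\tau}\leq2^{-k}$ for all $i\leq k$ and all
    $\tau$. Let $k^+$ name the least value of the clock greater than
    $k$. The sequence
    $$e_k=\bv{\exists i\leq k\ \ g_k<f(i)\leq g_{k^+}}$$
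    is negligible, so in the extension $e_k$ holds for only finitely
    many values $k$ of the clock. If $f(i)>g_{i^+}$, then $e_k$ holds
    for some value $k>i$ of the clock. Hence $f(i)\leq g_{i^+}$ for
    all large $i$.
  \end{proof}

  Let $\langle F_j:j<\omega\rangle$ be a $B$-name for a sequence of
  finite subsets of $\ell^\infty$. By Lemma \ref{komlos} and
  $\sigma$-closedness, for densely many $v\in\K$ it is forced that
  $\lim_iv_i(y)$ exists for all $y\in\bigcup_jF_j$. Apply Lemma
  \ref{bounding} to the rate of convergence and pass to a subsequence
  of $v$. This shows that for densely many $v$ it is also forced that
  $|v_j(y)-\lim_iv_i(y)|\leq2^{-j}$ for all large $j$ and all
  $y\in F_j$.

  A Cohen subset of $\omega_1$ adds a generic filter through any given
  condition of any $\sigma$-closed preorder of size at most
  $\aleph_1$. Take a generic filter on $\K$ which contains the
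  averaging sequence displayed in the statement of the proposition.
  Put $\Xi(y)=\lim_jv_j(y)$ for any $v$ in the filter for which the
  limit is forced to exist. This defines an expectation which
  satisfies (S2) with respect to every $v$ in the filter. In
  particular it satisfies the required inequality, and so it is a name
  for a mean. It is selective by the previous paragraph.
\end{proof}

The second construction produces means concentrated on prescribed
sets. Call a positive linear functional $\varphi$ on $\ell^\infty(C)$
a \textit{state} if $\varphi(y)=\E f$ whenever $y_k=f$ for all but
finitely many $k$. A state satisfies
$|\varphi(gy)|\leq\|y\|_\infty\E|g|$ for $g\in C$. So there is a
unique $\widehat y\in L^\infty$ such that
$$\varphi(gy)=\E(g\widehat y)\quad\mbox{for all }g\in C.$$
The map $y\mapsto\widehat y$ is positive and $C$-linear, and
$\widehat y=f$ if $y$ is eventually equal to $f$.

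\begin{lemma}\label{transfer}
  Let $\Xi$ be a $B$-name for a mean which vanishes on the negligible
  elements of $\ell^\infty(C)$, and let $\varphi$ be a state. There is
  a $B$-name $\Lambda$ for a mean with the following properties.
  \begin{enumerate}
  \item[(a)] If $X$ is a name for a subset of $\omega$ and
    $\varphi(X)=1$, then $\Lambda(X)=1$.
  \item[(b)] If $y,u\in\ell^\infty(C)$ and the numbers
    $\E\max(0,\widehat y-u_j)$ form a negligible sequence, then
    $\Lambda(y)\leq\Xi(u)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Given $y$, choose $w\in\ell^\infty(C)$ such that the sequence
  $\E|w_j-\widehat y|$ is negligible, and put $\Lambda(y)=\Xi(w)$.
  This does not depend on $w$, by the assumption on $\Xi$. If
  $\widehat y\geq0$ we can take $w\geq0$, and if $\widehat y\in C$ we
  can take $w$ constant. So $\Lambda$ is a name for a mean. In (a) we
  have $\widehat X=1$. In (b) the sequence $\max(0,w_j-u_j)$ is
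  negligible.
\end{proof}

\section{Iteration}

We now build the forcing. Let $V$ satisfy GCH and let
$\lambda,\kappa,\chi$ be as in Theorem \ref{main}. Let $\Gamma$ be the
ordinal product $\chi\cdot\kappa$, so that $\cf\Gamma=\kappa$. Add a
sequence $H$ of $\Gamma$ Cohen subsets of $\omega_1$ with countable
conditions, and write $V^\alpha=V[H\restriction\alpha]$. This forcing
is $\sigma$-closed, $\aleph_2$-cc and of size $\chi$. So the models
$V^\alpha$ have the same cofinalities and the same countable sequences
of ordinals, and they satisfy CH and $\chi^{<\kappa}=\chi$. Every
sequence of fewer than $\kappa$ ordinals in $V[H]$ lies in $V^\alpha$
for some $\alpha<\Gamma$.

In $V[H]$ we define a chain
$\langle B_\alpha,E_\alpha:\alpha\leq\Gamma\rangle$, taking martingale
limits at all limit stages. The algebra $B_0$ is the measure algebra
which adds $\lambda$ independent random points $x^\zeta$,
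$\zeta<\lambda$, of the space
$$\Omega=\prod_{n<\omega}\{0,\dots,2^n-1\}$$
with the uniform measure. Along with the chain we define
$B_\alpha$-names $\Xi_\alpha$ for means, for $\alpha<\Gamma$, such
that
\begin{enumerate}
\item[(I1)] $E_\alpha\Xi_\beta(y)=\Xi_\alpha(y)$ for
  $\alpha\leq\beta$ and $y\in\ell^\infty(C_\alpha)$,
\item[(I2)] $\Xi_\alpha(y)=0$ for every negligible
  $y\in\ell^\infty(C_\alpha)$,
\item[(I3)] $\Xi_\alpha$ is forced to be selective if $\alpha=0$ or
  $\cf\alpha=\omega$.
\end{enumerate}
We always choose the object with the least name in a fixed
well-ordering from $V$. In this way, for limit $\delta$, the
construction below $\delta$ and the algebra $B_\delta$ will belong to
$V^\delta$. By induction, $|C_\alpha|\leq\chi$. From now on $\delta$
stands for zero or a limit ordinal.

\subsection*{Tasks}

A \textit{task} at $\delta$ is a sequence
$\langle X_\xi:\xi<\mu\rangle$ of $B_\delta$-names for subsets of
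$\omega$, with $\omega\leq\mu<\kappa$, of one of the following two
kinds. To each task we attach a state $\varphi$ on
$\ell^\infty(C_\delta)$ such that $\varphi(X_\xi)=1$ for all $\xi$.

The task is \textit{small} if $\mu<\lambda$ and all finite
intersections of the $X_\xi$ are forced to be infinite. For finite
$F\subseteq\mu$ let $k_F$ name the least element of
$\bigcap_{\xi\in F}X_\xi$ above $|F|$. Take an ultrafilter
$\mathcal D$ on $[\mu]^{<\omega}$ which contains $\{F:\xi\in F\}$ for
each $\xi$, and put
$$\varphi(y)=\lim_{F\to\mathcal D}\E\,y_{k_F}.$$

The task is \textit{selective} if for some $\gamma\leq\delta$ the
$X_\xi$ are $B_\gamma$-names, and $B_\gamma$ forces that together with
the cofinite sets they generate an ultrafilter $U$ which is selective
as a mean. In this case put
$$\varphi(y)=\E\,U(E_\gamma y_\bullet).$$

To each $\delta<\Gamma$ we assign a name $A_\delta$ for a subset of
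$\omega$ and a task. We do it so that for each $i<\kappa$, the
ordinals $\delta\in[\chi\cdot i,\chi\cdot(i+1))$ list all
$B_{\chi\cdot i}$-names for subsets of $\omega$ and all tasks at
$\chi\cdot i$ which belong to $V^{\chi\cdot i}$. This is possible
because $\chi^{<\kappa}=\chi$. We regard the task assigned to $\delta$
as a task at $\delta$ and compute its state $\varphi_\delta$ in
$V^\delta$. Once $\Xi_\delta$ is defined, we let $\Lambda_\delta$ be
given by Lemma \ref{transfer} for $\Xi_\delta$ and $\varphi_\delta$.

\subsection*{Successor stages}

The step from $\alpha$ to $\alpha+1$ is determined by a
$B_\alpha$-name $\nu_\alpha$ for a charge which gives positive mass to
every point. We put
$$B_{\alpha+1}=B_\alpha^\omega,\qquad
C_{\alpha+1}=\ell^\infty(C_\alpha),\qquad
E_\alpha\restriction C_{\alpha+1}=\nu_\alpha,$$
and we extend the earlier expectations by composition. Let $N_\alpha$
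name the coordinate chosen by the generic filter. Thus a sequence
$y\in\ell^\infty(C_\alpha)$, viewed as an element of $C_{\alpha+1}$,
is the name $y_{N_\alpha}$. The algebras $B_\alpha$ and $B_{\alpha+1}$
give the same generic extensions, so $B_\alpha$-names for means remain
names for means.

Let $\pi$ be the probability measure on $\omega$ with
$\pi(k)=\frac1{(k+1)(k+2)}$. The block $[\delta,\delta+\omega)$
consists of steps of three types.

\begin{itemize}
\item At $\alpha=\delta$ we condition on $A_\delta$. Work in the
  extension by $B_\delta$ and let $p=\Xi_\delta(A_\delta)$. If
  $p\in\{0,1\}$, let $\nu_\delta=\pi$ and
  $\Xi_{\delta+1}=\Xi_\delta$. Otherwise let
  $\nu_\delta(2k)=p\,\pi(k)$ and $\nu_\delta(2k+1)=(1-p)\pi(k)$. Let
  $\Xi_{\delta+1}$ be $\Xi_\delta$ conditioned on $A_\delta$ if
  $N_\delta$ is even, and on $\omega\setminus A_\delta$ if $N_\delta$
  is odd.
\item At $\alpha=\delta+2n+1$ we put
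  $\nu_\alpha=(1-2^{-n})\Xi_\alpha+2^{-n}\pi$ and
  $\Xi_{\alpha+1}=\Xi_\alpha$.
\item At $\alpha=\delta+2n+2$ we put
  $\nu_\alpha=(1-2^{-n})\Lambda_\delta+2^{-n}\pi$ and
  $\Xi_{\alpha+1}=\Xi_\alpha$.
\end{itemize}

Property (I1) is immediate in all three cases. To check (I2), let
$y\in\ell^\infty(C_{\alpha+1})$ be negligible and nonnegative. Below
$\bv{N_\alpha=i}$ it agrees with a sequence
$y^i\in\ell^\infty(C_\alpha)$, and
$\nu_\alpha(\{i\})\,y^i_k\leq E_\alpha y_k$. By (I2) at $\alpha$ we
get $\nu_\alpha(\{i\})\,\Xi_\alpha(y^i)=0$, that is
$\Xi_\alpha(y^i)=0$. By (I1) and faithfulness,
$\Xi_{\alpha+1}(y^i)=0$ for all $i$. Hence $\Xi_{\alpha+1}(y)=0$.

\subsection*{Limit stages}

The following proposition completes the recursion.

\begin{proposition}
  If the construction has been carried out below $\delta$, then in
  $V^{\delta+1}$ there is a name $\Xi_\delta$ satisfying
  {\rm(I1)--(I3)}.
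\end{proposition}

\begin{proof}
  If $\delta=0$, then $\E$ is countably additive and $N_n=n$ is a
  clock. Proposition \ref{selective} gives $\Xi_0$. It satisfies (I2)
  because negligible sequences are forced to tend to zero.

  If $\delta>0$ and $y\in\ell^\infty(C_\alpha)$ for some
  $\alpha<\delta$, then by (I1) there is a unique $y^*\in C_\delta$
  with $E_\beta y^*=\Xi_\beta(y)$ for all $\beta\in[\alpha,\delta)$.
  Property (I1) at $\delta$ says that $\Xi_\delta(y)=y^*$. If
  $\cf\delta>\omega$, then by Proposition \ref{limit}(a) this formula
  defines $\Xi_\delta$, and (I2) is inherited.

  Suppose that $\cf\delta=\omega$. Choose an increasing cofinal
  sequence of ordinals $\alpha_n$ at which the step is of the second
  type, so that
  $$\nu_{\alpha_n}=(1-\eta_n)\Xi_{\alpha_n}+\eta_n\pi
  \quad\mbox{with }0<\eta_n\leq2^{-n}.$$
  Write $L_n=N_{\alpha_n}$.

  We claim that $\langle L_n:n<\omega\rangle$ is a clock for
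  $B_\delta$. Let $y\in\ell^\infty(C_\delta)$ be negligible, with
  $0\leq y\leq1$. Fix $n$ and write $E_{\alpha_n+1}y_{L_n}=w_{L_n}$,
  where $w\in\ell^\infty(C_{\alpha_n})$ and $0\leq w\leq1$. Then
  $$\eta_n\pi(k)w_k=E_{\alpha_n}\big(\bv{L_n=k}\,y_k\big)
  \leq E_{\alpha_n}y_k.$$
  Since $1/\pi(k)$ is a polynomial, $w$ is negligible. By (I2) we have
  $\Xi_{\alpha_n}(w)=0$, and hence $E_{\alpha_n}y_{L_n}\leq2^{-n}$.
  Lemma \ref{cantelli} proves the claim.

  Let $\Xi_\delta$ be given by Proposition \ref{selective} for this
  clock. Then (I2) and (I3) hold. To prove (I1), let
  $y\in\ell^\infty(C_\alpha)$ with $\alpha<\delta$ and $|y|\leq1$. We
  only consider $n$ with $\alpha_n\geq\alpha$. We have
  $$|E_{\alpha_n}y_{L_n}-E_{\alpha_n}y^*|\leq2\eta_n,$$
  so by Lemma \ref{levy} it is forced that
  $E_{\alpha_n}y_{L_n}\to y^*$. The differences
  $d_n=y_{L_n}-E_{\alpha_n}y_{L_n}$ lie in $C_{\alpha_{n+1}}$ and
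  satisfy $|d_n|\leq2$ and $E_{\alpha_n}d_n=0$. Expanding the square,
  we get
  $$E_{\alpha_{2^j}}\Big(\Big(2^{-j}\sum_{2^j\leq n<2^{j+1}}d_n
  \Big)^2\Big)\leq4\cdot2^{-j}.$$
  By Lemma \ref{cantelli} these averages of the $d_n$ are forced to
  tend to zero. So the corresponding averages of the $y_{L_n}$ tend to
  $y^*$. Applying the inequality of Proposition \ref{selective} to $y$
  and $-y$, we get $\Xi_\delta(y)=y^*$.
\end{proof}

Let $G\subseteq B_\Gamma$ be generic over $V[H]$. Put $W=V[H][G]$ and
$W_\alpha=V[H][G\cap B_\alpha]$. By Proposition \ref{limit}(a), if
$\cf\delta>\omega$, then each real of $W_\delta$ lies in an earlier
model. An infinite set is \textit{unsplit} by $A$ if it is almost
contained in $A$ or in $\omega\setminus A$.

\begin{lemma}\label{block}
  For each $\delta<\Gamma$ the following hold in $W_{\delta+\omega}$.
  \begin{enumerate}
  \item[(a)] The function $n\mapsto N_{\delta+2n+1}$ is dominating
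    over $W_\delta$.
  \item[(b)] Its range is unsplit by $A_{\delta'}$ for all
    $\delta'\leq\delta$.
  \item[(c)] The set $\{N_{\delta+2n+2}:n<\omega\}$ is an infinite
    pseudointersection of the task assigned to $\delta$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  If $Y_n$ are $B_{\delta+1}$-names for sets with
  $\Xi_{\delta+1}(Y_n)=1$, then
  $$E_{\delta+2n+1}\bv{N_{\delta+2n+1}\notin Y_n}\leq2^{-n}.$$
  By Lemma \ref{cantelli}, $N_{\delta+2n+1}\in Y_n$ for almost all
  $n$. Taking cofinite sets $Y_n$ we get (a). For (b), note that
  $b=\Xi_{\delta'+1}(A_{\delta'})$ belongs to $B_{\delta'+1}$. Let $Y$
  name $A_{\delta'}$ below $b$ and its complement below $1-b$. Then
  $\Xi_{\delta'+1}(Y)=1$, and so $\Xi_{\delta+1}(Y)=1$ by (I1) and
  faithfulness. Now take $Y_n=Y$. The same argument for
  $\Lambda_\delta$, together with Lemma \ref{transfer}(a), gives (c).
\end{proof}

\section{Preservation}

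In this section we show that the random points added at the first
stage keep $\covM$ small.

\begin{theorem}\label{preservation}
  In $W$, every $g\in\Omega$ is eventually different from $x^\zeta$
  for some $\zeta<\lambda$. In particular, $\covM\leq\lambda$.
\end{theorem}

\begin{proof}
  The second statement follows from the first, since the points
  eventually different from a given one form a meager subset of the
  Cantor space $\Omega$.

  Work in $V[H]$ and fix a name $g$. Let $M$ be an elementary submodel
  of a large $H(\vartheta)$ which contains $g$ and the whole
  construction, with $|M|<\lambda$ and $M\cap\lambda\in\lambda$. Pick
  $\zeta\in\lambda\setminus M$ and write $x=x^\zeta$.

  A \textit{$\beta$-test of exponent $c\in\omega$} is a family $\rho$
  of nonnegative elements $\rho_n(t)\in C_\beta$, for $n<\omega$ and
  $t<2^n$, such that $\sum_t\rho_n(t)\leq(n+2)^c$ for all $n$.
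  Expectations and charges are applied to tests coordinatewise. Since
  $x$ is a $B_0$-name, this commutes with substituting $x_n$ for $t$.
  Put
  $$S_k(\rho)=\min\Big(1,\sum_{n\geq k}\rho_n(x_n)\Big),\qquad
  \varepsilon^c_k=\sum_{n\geq k}(n+2)^c2^{-n}.$$
  The sequence $\langle\varepsilon^c_k:k<\omega\rangle$ is negligible.
  We prove by induction on $\beta\in M\cap(\Gamma+1)$ that
  \begin{equation}\label{fubini}\tag{$*$}
    E_\alpha S_k(\rho)\leq S_k(E_\alpha\rho)
  \end{equation}
  for all $\beta$-tests $\rho\in M$, all $\alpha\leq\beta$ in $M$ and
  all $k$.

  A $0$-test in $M$ depends only on the random points with indices in
  $M$, so it is independent of $x$. Hence (\ref{fubini}) with
  $\alpha=0$ implies that
  \begin{equation}\label{tail}\tag{$**$}
    \E S_k(\rho)\leq\varepsilon^c_k
  \end{equation}
  for all $\beta$-tests $\rho\in M$ of exponent $c$. By faithfulness,
  it is then forced that $S_k(\rho)\to0$. For the test
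  $\rho_n(t)=\bv{g(n)=t}$ this is the conclusion of the theorem.

  The case $\beta=0$ of (\ref{fubini}) is trivial. If
  $\cf\beta>\omega$, then $\rho$ is a $\gamma$-test for some
  $\gamma\in M\cap\beta$ and we use the inductive assumption. If
  $\cf\beta=\omega$ and $\alpha<\beta$, take in $M$ an increasing
  cofinal sequence $\langle\alpha_j:j<\omega\rangle$ with
  $\alpha_0=\alpha$, and put $h_j=S_k(E_{\alpha_j}\rho)$. By the
  inductive assumption $E_{\alpha_j}h_{j+1}\leq h_j$. Also,
  $$E_{\alpha_j}\min\Big(1,\sum_{k\leq n\leq m}\rho_n(x_n)\Big)
  \leq h_j$$
  for all $m$. So (\ref{fubini}) follows from Proposition
  \ref{limit}(b).

  It remains to treat $\beta=\alpha+1$. By the inductive assumption it
  suffices to prove (\ref{fubini}) for this $\alpha$. For
  $\gamma\leq\alpha$ in $M$, a \textit{$\gamma$-family} is a sequence
  $\langle\rho^d:d<\omega\rangle\in M$ of $\gamma$-tests with a common
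  exponent. Say that a name $\nu$ for a charge is \textit{tight} on
  such a family if $\inf_m\nu(S_m(\rho^\bullet))=0$. We have
  $$S_k(\rho^d)\leq\sum_{k\leq n<m}\rho^d_n(x_n)+S_m(\rho^d),$$
  so tightness implies that
  \begin{equation}\label{tight}\tag{$\dagger$}
    \nu(S_k(\rho^\bullet))\leq S_k(\nu(\rho^\bullet)).
  \end{equation}
  An $(\alpha+1)$-test in $M$ is the same as an $\alpha$-family, and
  (\ref{fubini}) is (\ref{tight}) for $\nu_\alpha$. So we need to show
  that $\nu_\alpha$ is tight on $\alpha$-families.

  Let $\alpha\in[\delta,\delta+\omega)$. Once the values of
  $N_\delta,\dots,N_{\alpha-1}$ are fixed, an $\alpha$-family agrees
  with a $\delta$-family. So it is enough to consider
  $\delta$-families. By (\ref{tail}) and dominated convergence,
  countably additive charges are tight. Convex combinations of tight
  charges are tight, so the proof will be complete once we have Lemmas
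  \ref{tight:xi} and \ref{tight:lambda} below.

  \begin{lemma}\label{tight:selective}
    If $\gamma\leq\alpha$ is in $M$ and $U\in M$ is a $B_\gamma$-name
    for a selective mean, then $U$ is tight on $\gamma$-families.
  \end{lemma}

  \begin{proof}
    Given a $\gamma$-family of exponent $c$, take in $M$ a name $v$
    for an averaging sequence satisfying (S1) and (S2) for the sets
    $F_j=\{\rho^\bullet_n(t):n\leq j,\ t<2^n\}$. Put
    $$\sigma_n(t)=U(\rho_n^\bullet(t))+
    \sum_{j<n}v_j(\rho_n^\bullet(t)).$$
    Then $\sigma\in M$ is a $\gamma$-test of exponent $c+1$. Work in
    the generic extension. Treating the terms with $n\leq j$ and $n>j$
    separately, for all large $j$ we get
    $$v_j(S_m(\rho^\bullet))\leq
    \sum_{n\geq m}v_j(\rho_n^\bullet(x_n))\leq
    (j+1)2^{-j}+\sum_{n\geq m}\sigma_n(x_n).$$
    By (S2), $U(S_m(\rho^\bullet))\leq S_m(\sigma)$. This tends to
    zero by (\ref{tail}).
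  \end{proof}

  \begin{lemma}\label{tight:xi}
    If $\delta\leq\alpha'\leq\alpha$, then $\Xi_{\alpha'}$ is tight on
    $\delta$-families.
  \end{lemma}

  \begin{proof}
    Each $\delta$-family is a $\gamma$-family for some
    $\gamma\leq\delta$ in $M$ which is zero or has cofinality
    $\omega$. By (I1), (I3) and Lemma \ref{tight:selective},
    $$E_\gamma\inf_m\Xi_{\alpha'}(S_m(\rho^\bullet))\leq
    \inf_m\Xi_\gamma(S_m(\rho^\bullet))=0.$$
    Now use the faithfulness of $E_\gamma$.
  \end{proof}

  \begin{lemma}\label{tight:lambda}
    The name $\Lambda_\delta$ is tight on $\delta$-families.
  \end{lemma}

  \begin{proof}
    Fix a $\delta$-family of exponent $c$. We first show that
    $$\varphi_\delta(S_m(\rho^\bullet))\leq\varepsilon^c_m.$$
    If the task at $\delta$ is small, then
    $[\mu]^{<\omega}\subseteq M$ because $\mu<\lambda$. So each
    $\rho^{k_F}$ is a $\delta$-test in $M$, and the inequality follows
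    from (\ref{tail}). If the task is selective, with ultrafilter $U$
    at stage $\gamma$, then $U$ and $\gamma$ are in $M$. By
    (\ref{fubini}), Lemma \ref{tight:selective}, (\ref{tight}) and
    (\ref{tail}), we get
    $$\E\,U(E_\gamma S_m(\rho^\bullet))\leq
    \E\,U(S_m(E_\gamma\rho^\bullet))\leq
    \E\,S_m(U(E_\gamma\rho^\bullet))\leq\varepsilon^c_m.$$

    Now let $h_m$ and $\bar\rho_n(t)$ be the images of the sequences
    $S_m(\rho^\bullet)$ and $\rho^\bullet_n(t)$ under the map
    $y\mapsto\widehat y$ given by $\varphi_\delta$. We have just shown
    that $\E h_m\leq\varepsilon^c_m$. This map is positive and
    $C_\delta$-linear, so $\bar\rho_n(t)\geq0$,
    $\sum_t\bar\rho_n(t)\leq(n+2)^c$, and for $j\geq m$
    $$h_m\leq\min\Big(1,\sum_{m\leq n\leq j}\bar\rho_n(x_n)\Big)
    +h_{j+1}.$$
    Approximating $\bar\rho$ by functions which are constant on the
    pieces of finite clopen partitions, we find in $M$ a
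    $\delta$-family $\langle\tau^j:j<\omega\rangle$ of exponent $c$
    such that
    $$\sum_{n\leq j}\ \sum_{t<2^n}\E|\tau^j_n(t)-\bar\rho_n(t)|
    \leq2^{-j}.$$
    Then for $j\geq m$ we have
    $$\E\max(0,h_m-S_m(\tau^j))\leq2^{-j}+\varepsilon^c_{j+1}.$$
    By Lemma \ref{transfer}(b),
    $\Lambda_\delta(S_m(\rho^\bullet))\leq
    \Xi_\delta(S_m(\tau^\bullet))$.
    The right-hand side tends to zero by Lemma \ref{tight:xi}.
  \end{proof}

  \noindent This completes the induction and proves Theorem
  \ref{preservation}.
\end{proof}

\section{Distributivity}

It remains to compute the other invariants. The main one is $\hh$.

\begin{proposition}\label{distributivity}
  In $W$ we have $\hh\geq\kappa$.
\end{proposition}

\begin{proof}
  For $\gamma<\Gamma$ let $R_\gamma$ be the family of infinite sets
  which are unsplit by all subsets of $\omega$ in $W_\gamma$, and
  whose increasing enumeration is dominating over $W_\gamma$. We claim
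  that $R_\gamma$ is dense in $W$. Given an infinite set $X$, choose
  $i<\kappa$ with $\gamma\leq\chi\cdot i$ and $X\in W_{\chi\cdot i}$.
  Lemma \ref{block}(b) for $\delta=\chi\cdot(i+1)$ gives a set unsplit
  by all subsets of $\omega$ in $W_{\chi\cdot i}$. Its image under the
  increasing enumeration of $X$ has the same property. By Lemma
  \ref{block}(a) this image has a subset in $R_\gamma$.

  Now work in $V[H]$. Let $\mu<\kappa$ be infinite and let $D_\xi$,
  $\xi<\mu$, be names for dense open families. We construct a
  continuous increasing sequence of ordinals $\gamma_\xi<\Gamma$ and
  $B_{\gamma_{\xi+1}}$-names $T_\xi$ such that it is forced that
  $$T_\xi\in D_\xi\cap R_{\gamma_\xi}\quad\mbox{and}\quad
  T_\xi\subseteq^*T_\eta\mbox{ for }\eta<\xi.$$
  It is enough to show that at each stage $\xi\leq\mu$ the sets
  $T_\eta$, $\eta<\xi$, are forced to have an infinite
  pseudointersection. This lets us continue the construction, and for
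  $\xi=\mu$ it gives a set which lies in all the $D_\eta$.

  Only the case $\cf\xi>\omega$ needs an argument. In this case every
  real of $W_{\gamma_\xi}$ lies in $W_{\gamma_\eta}$ for some
  $\eta<\xi$. So the sets $T_\eta$ generate an ultrafilter $U$ in
  $W_{\gamma_\xi}$. We check that $U$ is a selective mean there. Let
  $\langle F_j:j<\omega\rangle\in W_{\gamma_\eta}$ be a sequence of
  finite subsets of $\ell^\infty$. Each $y\in\bigcup_jF_j$ converges
  to $U(y)$ along $T_\eta$. So there is $f\in W_{\gamma_{\eta+1}}$
  such that $|y_k-U(y)|\leq2^{-j}$ whenever $y\in F_j$ and
  $k\in T_\eta\setminus f(j)$. Let $t_j$ be the $j$-th element of
  $T_{\eta+1}$. For almost all $j$ we have
  $t_j\in T_\eta\setminus f(j)$. Hence the point masses at the $t_j$
  satisfy (S1). They satisfy (S2) because $T_{\eta+1}\in U$.

  Thus $\langle T_\eta:\eta<\xi\rangle$ is a selective task. It
  belongs to $V^{\chi\cdot i}$ for all large $i<\kappa$, so it is
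  assigned to some $\delta$. Lemma \ref{block}(c) gives the
  pseudointersection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
  The model $W$ has the same cofinalities as $V$. In $W$ we have
  $\cc=\chi$, since $|B_\Gamma|\leq\chi$ and each block adds a new
  real. By Lemma \ref{block}(a) and $\cf\Gamma=\kappa$ we have
  $\dd\leq\kappa$. So $\hh=\dd=\kappa$ by Proposition
  \ref{distributivity}. Every family of fewer than $\lambda$ sets with
  infinite finite intersections is named by a small task, so
  $\pp\geq\lambda$ by Lemma \ref{block}(c). Together with Theorem
  \ref{preservation}, this gives
  $$\pp=\addM=\covM=\lambda.$$
  The theorem is now proved in the case $\theta=\lambda$.

  If $\theta<\lambda$, we lower $\pp$ by a standard device (cf.\
  \cite{gkms}). Force over $W$ with the tree $Q=(2^{<\theta})^V$,
  which has size $\theta$. If $\theta=\aleph_1$, then $Q$ is
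  $\sigma$-closed in $V[H]$, and $W$ is a ccc extension of $V[H]$. If
  $\theta\geq\aleph_2$, then $W$ is a $\theta$-cc extension of $V$. In
  both cases Easton's lemma shows that $Q$ adds to $W$ no new
  sequences of ordinals of length less than $\theta$. So $Q$ adds no
  reals, preserves cofinalities, and preserves $\pp\geq\theta$.

  Since $\pp>\theta$ in $W$, we can choose there infinite sets $X_q$,
  $q\in Q$, which are $\subseteq^*$-decreasing along branches and
  satisfy $X_{q^\smallfrown0}\cap X_{q^\smallfrown1}=\emptyset$. The
  generic branch could be defined in $W$ from any pseudointersection
  of the sets along it. Hence $Q$ forces $\pp=\theta$.

  Every new family of fewer than $\lambda$ meager Borel sets is
  contained in such a family from $W$. So $\addM=\covM=\lambda$ still
  holds. Finally, suppose that $D_\xi$, $\xi<\mu<\kappa$, are
  $Q$-names for dense open families. For $q\in Q$ and $\xi<\mu$, the
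  family
  $$\{X:\exists q'\leq q\ \ q'\Vdash X\in D_\xi\}$$
  is dense and open in $W$. There are fewer than $\kappa$ of these
  families, and a set which lies in all of them is forced to lie in
  every $D_\xi$. So $\hh=\dd=\kappa$ is preserved as well.
\end{proof}

\end{document}
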